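# Level clusters and divergent spectral correlations in generic systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Berry–Robnik picture predicts that, as $\hbar\to0$, the unfolded spectrum of a generic mixed system behaves like an independent superposition of Poissonian and random matrix sequences. All correlation functions of such a superposition are finite. We prove that in two degrees of freedom this prediction fails at high order. For almost every smooth Hamiltonian with an elliptic closed orbit, and for an open dense set of such Hamiltonians, the $n$-level correlations tend to infinity for $n\ge9$ and are unbounded for $n\ge7$. For almost every such Hamiltonian and every small $\hbar$, some interval of one mean spacing contains $\hbar^{-1/4+\varepsilon}$ levels, and the distribution of the number of levels has a power law tail. The clusters come from twistless closed orbits, which we show to exist in almost every mixed system. The divergence also holds for an open set of Schrödinger operators that includes an integrable one.

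PACS numbers: 03.65.Sq, 05.45.Mt

## 1 Introduction

This paper concerns the following question. *For a generic Hamiltonian whose phase space contains both invariant tori and chaotic motion, do the correlations of the energy levels approach a universal limit as $\hbar\to0$?*

The expected answer is due to Berry and Robnik (1984). The tori contribute a Poissonian sequence (Berry and Tabor 1977), each chaotic component contributes a random matrix sequence (Bohigas *et al* 1984), and the sequences are independent. Robnik (1998) formulated this for all the counting probabilities $\mathrm E(k,L)$, which he treats as equivalent to the collection of all $n$-point correlation functions. He identified two limitations of universality, the outer energy scale and dynamical localization. Both disappear as $\hbar\to0$.

Rigorous work has supported parts of this picture. Gomes (2018) proved the separation of eigenstates in almost every mushroom billiard, and Gomes and Hassell (2022) proved scarring on KAM tori. Poisson statistics is known for random lattice point models (Major 1992). On flat tori, Poissonian pair correlation is known in many cases (Sarnak 1997, Eskin *et al* 2005, Kim *et al* 2026), and Aistleitner *et al* (2018) studied the triple correlation.

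The known failures of local statistics come from symmetry, such as the doublets of Shnirelman (1975), or from arithmetic. Sarnak (1997) found failure of the pair correlation on a residual set of flat tori of measure zero. Rudnick *et al* (2001) found divergent five-level correlations of $\alpha n^2 \bmod 1$ for well approximable $\alpha$. El-Baz *et al* (2015) studied divergent moments caused by lattice lines. For mixed systems, Berry *et al* (2000) predicted that bifurcations dominate the moments of the fluctuating part of the spectral staircase, which is a long-range quantity. Level bunching was discussed by Makino and Tasaki (2003) and seen numerically by Arita and Brack (2008).

We prove that there is a third limitation of universality. It acts on the scale of one mean spacing, persists as $\hbar\to0$, and is present in almost every mixed system with two freedoms. Its source is an inflection point of an energy contour in the plane of actions. Such points are known to enlarge lattice point remainders (Colin de Verdière 1977). Here the slope at the inflection varies with the energy and so passes through rational values. A row of quantized actions then follows the contour very closely.

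Section 2 states the results. Section 3 contains the quantum argument and section 4 the classical one.

## 2 The main assertion

### 2.1 Systems and statistics

Let $\mathcal H$ be the space of smooth real functions $H(\mathbf q,\mathbf p)$ on $\mathbb R^4$ such that $H-(|\mathbf q|^2+|\mathbf p|^2)/2$ is bounded together with all its derivatives. We give it the topology of uniform convergence of each derivative. The Weyl quantization $\hat H$ has discrete eigenvalues $\lambda_j$. The condition at infinity is only a normalization, since the proofs take place near one closed orbit.

A closed orbit is *elliptic* if its Poincaré map has multipliers $e^{\pm2\pi i\alpha}$ with $2\alpha\notin\mathbb Z$. Fix a bounded open energy interval $I$. Let $\mathcal M$ be the open set of $H\in\mathcal H$ that have no critical value in $\bar I$ and have an elliptic closed orbit with energy in $I$. These are our mixed systems.

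Unfold the spectrum by $x_j=\mathcal N(\lambda_j)$, where $\mathcal N(E)=(2\pi\hbar)^{-2}\operatorname{vol}\{H\le E\}$. On $I$ we have $\mathcal N'\asymp\hbar^{-2}$, so $\mathcal N(I)$ has length $X\asymp\hbar^{-2}$. Let $\mathrm E_\hbar(k,L)$ be the fraction of $x\in\mathcal N(I)$ for which $[x,x+L]$ contains exactly $k$ unfolded levels. The $n$-level correlation is

$$R_n(f)=\frac1X\sum f(x_{j_2}-x_{j_1},\dots,x_{j_n}-x_{j_1}),\tag{1}$$

summed over distinct indices with $\lambda_{j_1}\in I$. Throughout, $f\ge0$ is continuous and compactly supported, with $f(0)>0$.

The Berry–Robnik prediction is

$$\mathrm E_{BR}(k,L)=\sum_{k_1+k_2+\dots=k}\ \prod_j \mathrm E_j(k_j,\rho_jL),\qquad\sum_j\rho_j=1,\tag{2}$$

averaged over $I$ if the measures $\rho_j$ depend on the energy. Here $\mathrm E_1$ is Poissonian and the other $\mathrm E_j$ are GOE or GUE.

The GUE and GOE correlation functions are determinants and Pfaffians of bounded kernels (Mehta 1991). By Hadamard's inequality they are at most $C^nn^{n/2}$. Hence $\sum_kz^k\mathrm E_j(k,\ell)\le e^{C\ell}$ for $z>1$ and $\ell\le L$, with $C=C(z,L)$. Multiplying over $j$ gives

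$$\sum_kz^k\,\mathrm E_{BR}(k,L)\le e^{CL}.\tag{3}$$

Thus, whatever the $\rho_j$ are, (2) predicts finite correlations of every order and a tail that decays faster than any exponential.

### 2.2 Twistless orbits and clusters

An elliptic orbit belongs to a family parametrized by the energy. Away from low resonances, the Birkhoff normal form of its Poincaré map has rotation number

$$\alpha(E)+\tau(E)J+\tfrac12\upsilon(E)J^2+\cdots,$$

where $J\ge0$ is the transverse action. We call the orbit *twistless of order $m$* if, at its energy $E_*$,

$$\tau=0,\qquad\alpha'\tau'\upsilon\ne0,\qquad j\alpha\notin\mathbb Z\quad(1\le j\le2m).\tag{4}$$

Primes denote derivatives in $E$. The zero of $\tau$ is simple, so having such an orbit with energy in $I$ is an open condition on $H$.

**Theorem 1.** *Let $H\in\mathcal M$ have a twistless orbit of order $m\ge13$ with energy in $I$, and put $\delta=3/m$. Given $L$, $n$ and $f$, there is $c>0$ with the following properties.*

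*(i) For every sufficiently small $\hbar$,*

$$\sum_{j\ge k}\mathrm E_\hbar(j,L)\ge c\,\hbar^{1+4\delta}k^{-4}\qquad(1\le k\le c\hbar^{-1/4+\delta}),\tag{5}$$

$$R_n(f)\ge c\,\hbar^{\,2-n(1/4-\delta)}.\tag{6}$$

*(ii) Every interval $[\hbar_0/2,\hbar_0]$ with $\hbar_0$ sufficiently small contains a value $\hbar$ for which some unfolded interval of length $L$ holds at least $c\hbar^{-1/3+\delta}$ levels, and*

$$R_n(f)\ge c\,\hbar^{\,2-n(1/3-\delta)}.\tag{7}$$

### 2.3 Classically mixed systems

To define "almost every", take any $H^0\in\mathcal H$ and put

$$H=H^0+\sum_jc_j\xi_j\phi_j.\tag{8}$$

The $\phi_j$ are the Hermite functions on $\mathbb R^4$, ordered by degree, and the $c_j$ are nonzero and rapidly decreasing. The $\xi_j$ are independent, and either standard Gaussian or uniform on $[-1,1]$. The sum is almost surely a Schwartz function, and it can be made as small as we wish.

**Theorem 2.** *Almost surely, every neighbourhood of every elliptic closed orbit of $H$ contains a closed orbit that is twistless of every order.*

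**Corollary 3.** *For almost every $H$ in (8) that belongs to $\mathcal M$, the conclusions of Theorem 1 hold for every $\delta\in(0,1/4)$. In particular,*

$$\lim_{\hbar\to0}R_n(f)=\infty\quad(n\ge9),\qquad\limsup_{\hbar\to0}R_n(f)=\infty\quad(n\ge7).\tag{9}$$

*Statement (9) also holds on an open dense subset of $\mathcal M$.*

*Proof.* The first assertion combines the two theorems. For the last, take $m=120$. Then $9(1/4-\delta)>2$ and $7(1/3-\delta)>2$. The set of $H\in\mathcal M$ with a twistless orbit of this order in $I$ is open. It is dense by Theorem 2, applied with small $c_j$. ∎

By (3) and (5), the ratio of the true tail to the Berry–Robnik tail tends to infinity throughout the range $\varepsilon\log(1/\hbar)\le k\le c\hbar^{-1/4+\delta}$, for any $\varepsilon>0$. For almost every mixed system, the moments $\sum_kk^s\mathrm E_\hbar(k,L)$ tend to infinity for all real $s>8$.

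### 2.4 Schrödinger operators and integrable systems

Condition (4) can be checked by hand. Let $H=|\mathbf p|^2/2+V$ with

$$V=q_1^4+D\tanh^2q_2$$

on the compact set where this expression is at most $3D/4$. Outside that set, extend $V$ with larger values so that $H\in\mathcal H$. Take $D/2\in I$ and $\bar I\subset(0,3D/4)$.

Put $\nu=\sqrt{2D}$. The second oscillator has energy $\nu J-J^2/2$ at action $J$. The first has action $bE_1^{3/4}$, where $b>0$ is a constant and $E_1=E-\nu J+J^2/2$ is its energy. The rotation number and its derivative are

$$\omega=\tfrac{3b}4(\nu-J)E_1^{-1/4},\qquad\partial_J\omega=-\tfrac{3b}4E_1^{-5/4}\Big[E_1-\tfrac14(\nu-J)^2\Big].$$

At $J=0$ the bracket vanishes for $E_*=D/2$. There its $E$-derivative is $1$ and its $J$-derivative is $-\nu/2$. Also $\alpha'\ne0$, and $\alpha(E_*)=\frac{3b}4\sqrt{2\nu}$ is irrational for all but countably many $D$.

For these $D$, statement (9) holds for $-\frac12\hbar^2\Delta+V$ and for all potentials in a $C^\infty$ neighbourhood of $V$. So the Berry–Tabor prediction for the correlation functions also fails, and the failure is stable under perturbation.

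## 3 Quantization near a twistless orbit and the clusters of levels

In this section we prove Theorem 1. Constants $c,C>0$ may change from line to line. They do not depend on $\hbar$ or $k$.

### 3.1 Approximate levels

We use coordinates $(\theta,A;y,\eta)$ on $T^*(S^1\times\mathbb R)$, with $z=y+i\eta$ and $J=|z|^2/2$. Let $2\pi A_*=\oint\mathbf p\cdot d\mathbf q$ be the action of the orbit. Give $A-A_*$ weight 2 and $z,\bar z$ weight 1. A function has weight at least $w$ if all monomials in its Taylor expansion in these variables do.

We use two standard results. Constructions of this kind appear in Guillemin and Paul (2010).

The first is the Birkhoff normal form. Under the nonresonance condition in (4), there is a symplectic map $\kappa$ from a neighbourhood of the circle $\{A=A_*,\,z=0\}$ onto a neighbourhood of the orbit, such that

$$H\circ\kappa=h_0(A,J)+r_0.$$

Here $h_0$ is a polynomial, $\partial_Ah_0(A_*,0)\ne0$, and $r_0$ has weight at least $2m$.

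The second is the quantization of $\kappa$ (Hitrik and Sjöstrand 2004, section 2; see Zworski 2012 for the smooth calculus). There is a microlocally unitary Fourier integral operator $U$ associated with $\kappa$. It acts on functions satisfying $u(\theta+2\pi,y)=e^{2\pi i\mu}u(\theta,y)$. Our choice of $A_*$ makes the actions of corresponding loops equal, so $\mu$ is a Maslov constant independent of $\hbar$. By Egorov's theorem, $U^*\hat HU$ has Weyl symbol $H\circ\kappa+\hbar p_1+O(\hbar^2)$ near the circle, with $p_1$ real.

The operators $\hat A=-i\hbar\partial_\theta$ and $\hat J=(-\hbar^2\partial_y^2+y^2)/2$ have a joint orthonormal eigenbasis, indexed by the lattice

$$\mathcal L=\{(\hbar(l+\mu),\ \hbar(j+\tfrac12)):\ l\in\mathbb Z,\ j=0,1,2,\dots\}.$$

**Lemma 4.** *There is a real polynomial $h_1(A,J)$ with the following property. Put $g=h_0+\hbar h_1$ and fix $C_0$. Suppose that $k$ points of $\mathcal L$ lie within $C_0\hbar^\delta$ of $(A_*,0)$ and satisfy $|g-E|\le C_0\hbar^2$. Then $\hat H$ has at least $k$ eigenvalues in $[E-C\hbar^2,E+C\hbar^2]$.*

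*Proof.* Replacing $U$ by $Ue^{i\mathrm{Op}(\beta)}$, with $\beta$ real, adds $\pm\{H\circ\kappa,\beta\}$ to $p_1$. The bracket with the weight 2 part of $h_0$ multiplies $e^{ij\theta}(A-A_*)^az^b\bar z^{b'}$ by a nonzero constant times $j\pm\alpha(b-b')$. For weights below $2m$, this vanishes only when $j=0$ and $b=b'$. The other terms of $H\circ\kappa$ raise the weight. Solving one weight at a time, we arrange that $p_1=h_1(A,J)+r_1$, with $r_1$ of weight at least $2m$.

Let $\psi$ be a basis vector with $|A-A_*|\le r$ and $J\le r$, where $\hbar\le r\le1$. We claim that a compactly supported symbol $F$ of weight at least $w$ satisfies

$$\|\mathrm{Op}(F)\psi\|\le C_F\,r^{w/2}.\tag{10}$$

For $w\le0$ this is the Calderón–Vaillancourt theorem. Otherwise Taylor's formula writes $F$ as a sum of products $F_1\ell$, where $\ell$ is one of $A-A_*,z,\bar z$ and the weights add up to at least $w$. Since $\ell$ is linear,

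$$\mathrm{Op}(F_1\ell)=\mathrm{Op}(F_1)\hat\ell+\text{const}\cdot\hbar\,\mathrm{Op}(\{F_1,\ell\}).$$

The bracket has weight at least $w-2$. The vector $\hat\ell\psi$ is a multiple of $\psi$ or of a neighbouring basis vector. Its norm is $O(r)$ if $\ell=A-A_*$, and $O(r^{1/2})$ otherwise. Induction on $w$ proves (10).

Let $v$ be a unit vector in the span of the $k$ basis vectors of the lemma. There are $O(\hbar^{-2})$ of these, and they are microlocalized near the circle. So cutoffs introduce only $O(\hbar^\infty)$ errors, and $\|Uv\|=1+O(\hbar^\infty)$. Three other errors occur.

- By (10) with $r=C_0\hbar^{3/m}$, the cut-off remainders $r_0,r_1$ contribute $O(\hbar^3)$ on each basis vector. By the Cauchy–Schwarz inequality they contribute $O(\hbar^2)$ on $v$.
- The $O(\hbar^2)$ part of the symbol has operator norm $O(\hbar^2)$.
- The difference $\mathrm{Op}(g)-g(\hat A,\hat J)$ is $\hbar^2$ times a polynomial in $\hat A,\hat J,\hbar$. It is diagonal and contributes $O(\hbar^2)$.

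Hence $\|(\hat H-E)u\|\le C\hbar^2\|u\|$ on a subspace of dimension $k$. If the interval contained fewer than $k$ eigenvalues, some nonzero $u$ in this subspace would be orthogonal to their eigenvectors and would violate the inequality. ∎

The lemma counts true eigenvalues. It requires no assumption about the chaotic states or their coupling to the regular ones.

### 3.2 An inflection with rational slope

Solve $g(A,J)=E$ as $A=K(E,J)$, and put $\omega=-K_J$. Subscripts on $K$, $\omega$ and $S$ denote partial derivatives. These functions are smooth near $(E_*,0)$, including for negative $J$, and depend smoothly on $\hbar$. Moreover $K_E\ne0$.

At $\hbar=0$, $\omega$ is the rotation number of the normal form $h_0$. The remainder $r_0$ does not affect the invariants in (4). Up to a choice of orientation and of the integer part of $\alpha$, we therefore have

$$\omega=\alpha,\quad\omega_J=0,\quad\omega_E=\alpha',\quad\omega_{EJ}=\tau',\quad\omega_{JJ}=\upsilon\qquad\text{at }(E_*,0).$$

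In particular, $(E,J)\mapsto(\omega,\omega_J)$ is a local diffeomorphism.

Let $\hbar\in[\hbar_0/2,\hbar_0]$, and put $r=\hbar_0^\delta$ and $Q=\lceil1/r\rceil$. Choose an integer $P$ such that $d=P/Q-\alpha$ satisfies $1/Q\le|d|\le2/Q$ and has the sign of $-\tau'/(\alpha'\upsilon)$. The equations $\omega=P/Q$, $\omega_J=0$ have a solution

$$E_0=E_*+\frac d{\alpha'}+O(r^2+\hbar),\qquad J_0=-\frac{\tau'd}{\alpha'\upsilon}+O(r^2+\hbar).\tag{11}$$

Thus $0<J_0\le Cr$ and $|E_0-E_*|\le Cr$.

Define $S(E,J)=K(E,J)+PJ/Q$. For each integer $l$, the points

$$(A,J)=\big(\hbar(l-Pi+\mu),\ \hbar(Qi+\tfrac12)\big),\qquad i=0,1,2,\dots,$$

belong to $\mathcal L$. We call them the row $l$. They lie on the line

$$A+PJ/Q=s_l,\qquad s_l=\hbar\big(l+\mu+P/(2Q)\big).$$

Since $g(K(E,J),J)=E$, the points of this row near $(A_*,0)$ satisfy

$$|g(A,J)-E|\le C\,|S(E,J)-s_l|.\tag{12}$$

The equation $S_J=0$ is equivalent to $\omega=P/Q$, and defines a curve $E=e(J)$ through $(E_0,J_0)$. Along it $e'=-\omega_J/\omega_E$. Hence $e'(J_0)=0$, while $e''(J_0)=-\omega_{JJ}/\omega_E$ is bounded away from zero.

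Put $\sigma(J)=S(e(J),J)$, so that $\sigma'=K_Ee'$. For $0\le t\le c$ we obtain

$$|\sigma'(J_0+t)|\asymp t,\qquad|S_{JJ}(e(J_0+t),J_0+t)|\le Ct.\tag{13}$$

### 3.3 The clusters

Let $k\ge1$ be an integer with $kQ\le c\hbar^{-1/4}$, and put

$$T=(kQ)^{-2},\qquad w=kQ\hbar.$$

Both numbers are at most $r$. By (13), $\sigma$ is monotone on $[J_0,J_0+T]$, and its range there has length at least $cT^2$. The numbers $s_l$ are spaced by $\hbar$. So this range contains at least $c\hbar^{-1}(kQ)^{-4}$ of them, and at least one.

For each such $l$, define $J_l$ by $\sigma(J_l)=s_l$ and put $E_l=e(J_l)$. Since $\sigma'=K_Ee'$, the energies $E_l$ are at least $c\hbar$ apart.

Exactly $k$ points of row $l$ have $J_l\le J<J_l+w$. They lie within $Cr$ of $(A_*,0)$. At $(E_l,J_l)$ we have $S=s_l$, $S_J=0$ and $|S_{JJ}|\le CT$. Taylor's formula and (12) give, at these $k$ points,

$$|g-E_l|\le C(Tw^2+w^3)\le C\hbar^2.\tag{14}$$

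By Lemma 4, at least $k$ eigenvalues lie within $C\hbar^2$ of each $E_l$.

After unfolding, each cluster occupies an interval of bounded length. Divide it into $M=M(L)$ pieces of length at most $L/2$. One piece contains at least $k/M$ levels, and it lies inside $[x,x+L]$ for a set of $x$ of measure at least $L/2$. These sets are disjoint for different clusters. Dividing their total measure by $X\asymp\hbar^{-2}$, and replacing $k$ by $Mk$, proves (5).

For (6), take $k\asymp\hbar^{-1/4+\delta}$. Choose $L$ so small that $f\ge f(0)/2$ on $[-L,L]^{n-1}$. A single cluster then contributes at least $c\hbar^2k^n$ to (1).

For (ii), we choose $\hbar$ so that a row passes exactly through the inflection point. Keep $P$ and $Q$ fixed. Then $\sigma(J_0)=\sigma_0+O(\hbar)$ depends continuously on $\hbar$, where $\sigma_0$ is its value for $g=h_0$. By (11),

$$\sigma_0=A_*+K_E(E_*,0)\,\frac d{\alpha'}+O(r^2).$$

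So $|\sigma_0|\ge cr$ for small $r$, whether or not $A_*$ vanishes. As $\hbar$ runs over $[\hbar_0/2,\hbar_0]$, the ratio $\sigma(J_0)/\hbar$ changes by at least $cr/\hbar_0-C>1$. Hence $\sigma(J_0)=s_l$ for some $\hbar$ and some $l$.

For this row we have $J_l=J_0$, and (14) holds with $T=0$ and $k=\lfloor\hbar^{-1/3}/Q\rfloor$. Lemma 4 and the same subdivision give the cluster in (ii) and the bound (7). This proves Theorem 1. ∎

## 4 Twistless orbits in almost every mixed system

We now prove Theorem 2. The coefficient $\tau$ has a pole at the 1:3 resonance, which is known to produce sign changes (Moeckel 1990, Dullin *et al* 2000). We show that near any elliptic orbit there is a family of closed orbits along which a sign change must occur. The idea of following an orbit until it disappears is taken from Yorke and Alligood (1985).

### 4.1 Conditions that hold almost surely

Let $f_E$ be the family of Poincaré maps of a closed orbit traversed once. At an elliptic orbit, orient the section so that the linear part rotates counterclockwise with $0<\alpha<1/2$. Then $\tau$ is a smooth function of the 3-jet of $f_E$ for $\alpha\ne1/3$. At $\alpha=1/4$ it is read from the resonant normal form. When $\alpha=P/Q$ in lowest terms, let $B$ be the amplitude of the lowest resonant term $BJ^{Q/2}\cos Q\varphi$.

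**Lemma 5.** *Almost surely, all closed orbits of (8) have the following properties.*

*(a) If the trace of $Df_E$ is 2, the orbit is a nondegenerate saddle-centre, as in (S) below.*

*(b) At an elliptic orbit, $\alpha'$ and $\alpha''$ do not both vanish. If $\alpha$ is rational, then $\alpha'\ne0$, $B\ne0$ and, for $\alpha\ne1/3$, $\tau\ne0$.*

*(c) At an elliptic orbit with $\tau=0$, we have $\alpha'\tau'\upsilon\ne0$.*

*(d) At rational energies, the stable and unstable manifolds of hyperbolic orbits meet transversally.*

*Proof.* We use the perturbation argument of Takens (1970) and Robinson (1970). Choose a flow box around a point of the orbit, with coordinates $(t,E,z)$ in which $H=E$. Add a small multiple of $\chi(t)G(z,E)$ to $H$, where $\chi$ is a bump function and $G$ is cut off. To first order, this composes $f_E$ with the Hamiltonian flow of $G(\cdot,E)$.

As $G$ is arbitrary, the derivative with respect to $H$ of any finite jet of $(z,E)\mapsto f_E(z)$ is onto the tangent space of jets of area-preserving families. The span of the $\phi_j$ is dense in the Schwartz space. So finitely many parameters $\xi_1,\dots,\xi_N$ already give a surjective derivative, on a neighbourhood of the given $(H,z,E)$.

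A failure of (a), (b) or (c) places a jet in a countable union of submanifolds of codimension at least four. Two conditions say that $z$ is fixed, one selects the case, and at least one expresses the degeneracy. Fix the remaining $\xi_j$. The bad points $(\xi_1,\dots,\xi_N,z,E)$ then form countably many manifolds of dimension at most $N-1$. Their projection to the parameters has measure zero. Fubini's theorem and a countable cover by such neighbourhoods prove (a)–(c).

For (d), place the flow box on an orbit lying in both manifolds. The same perturbations displace the unstable curve in the section arbitrarily relative to the stable curve. Sard's theorem gives local transversality for almost all $(\xi_1,\dots,\xi_N)$, and we conclude as before. ∎

From now on $H$ satisfies (a)–(d).

### 4.2 The twist near three bifurcations

We recall the generic bifurcations (Meyer 1970) and their normal forms (Takens 1974; Arnold *et al* 2006, chapter 8). Let $E_b$ be the bifurcation energy.

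**(S) Saddle-centre.** Up to a remainder of arbitrarily high order, $f_E$ is the time-one map of

$$\pm y^2/2+b_1x^3+b_2(E-E_b)x+\cdots,\qquad b_1b_2\ne0.$$

The natural scaling is $x\sim\epsilon^2$, $y\sim\epsilon^3$, $|E-E_b|=\epsilon^4$. The limiting Hamiltonian is a cubic oscillator.

**(R) Resonance $\alpha(E_b)=P/Q$ with $Q\ge5$.** Up to such a remainder, $f_E$ is the rotation by $2\pi P/Q$ composed with the time-$2\pi$ map of

$$(\alpha(E)-P/Q)J+\tau J^2/2+\dots+BJ^{Q/2}\cos Q\varphi+\cdots.$$

On one side of $E_b$, the part independent of $\varphi$ has a critical point $J_E\sim(P/Q-\alpha(E))/\tau>0$. Put $J=J_E+\epsilon Y$ with $\epsilon=J_E^{Q/4}$. The limiting Hamiltonian is the pendulum $\tau Y^2/2+B\cos Q\varphi$.

In both cases, exactly one elliptic and one hyperbolic orbit of the relevant period bifurcate, on one side of $E_b$. In the scaled variables, their return map is the flow, for a time of order $\epsilon$, of a Hamiltonian tending to the stated limit. The error is smaller than any prescribed power of $\epsilon$, together with any fixed number of derivatives.

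The small denominators in the twist of the elliptic orbit are powers of $\epsilon$, so this error does not affect its sign. An oscillator with potential $x^2/2+ux^3+vx^4+\cdots$ has frequency $1+(3v-15u^2/2)J+\cdots$. The coefficient of $J$ is negative both for the cubic oscillator and for the pendulum. Therefore

$$\tau<0\quad\text{on the bifurcating elliptic orbit, near (S) or (R).}\tag{15}$$

**(T) Tripling.** Near $\alpha=1/3$ with $B\ne0$, we have $\tau=-b/(\alpha-1/3)+O(1)$, with $b$ positive and bounded away from zero (Dullin *et al* 2000, equation (21)). Hence

$$\tau\to+\infty\quad\text{as }\alpha\uparrow1/3.\tag{16}$$

### 4.3 An orbit with negative multipliers

Take any elliptic orbit, and call the corresponding family of fixed points of $f_E$ the centre. By (b), its rotation number is not constant on any interval. So there is an arbitrarily close energy $E_b$ with $\alpha(E_b)=P/Q$ in lowest terms and $Q\ge5$. Reverse the orientation at the centre if necessary, so that $\tau_b=\tau(E_b)>0$.

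In normal form coordinates, $f_E$ advances the angle by $\alpha(E)+\tau(E)J+O(J^{3/2})$ turns. Choose a small $\rho>0$, and then a small interval $W$ around $E_b$, so that for $E\in W$:

- on $\{J\le\rho\}$, the advance lies between $\alpha(E)+\tau_bJ/2$ and $\alpha(E)+2\tau_bJ$;
- $|\alpha(E)-P/Q|<\tau_b\rho/100$;
- there is an invariant circle around the centre in $\{\rho/2<J<\rho\}$, by the twist theorem of Moser (1962).

Choose $E_+\in W$ with $\alpha(E_+)>P/Q$. Choose a rational energy $E_-\in W$ with $\alpha(E_-)<P/Q$, so close to $E_b$ that the pendulum description (R) applies.

**Lemma 6.** *The map $f_{E_-}$ has periodic orbits in $\{0<J<\rho\}$ with trace less than $-2$, period $Q'$ and rotation number $P'/Q'$ in lowest terms, where $P'/Q'$ is arbitrarily close to $P/Q$ and $Q'$ is arbitrarily large.*

*Proof.* The $Q$ saddles of the island chain form one periodic orbit, with multipliers $\Lambda^{\pm1}$ and $\Lambda>1$. Between adjacent saddles, the outer unstable and stable branches are graphs over $\varphi$ close to the pendulum separatrix.

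These branches intersect, by the classical area argument (compare Zehnder 1973). Indeed, suppose they did not. Since $f_{E_-}$ permutes the $Q$ cells transitively, the unstable branch would pass on the same side of the stable one in every cell. Join the branches by short vertical segments to form a closed curve around the centre. Then $f_{E_-}^Q$ would change the area enclosed by this curve, which is impossible.

By (d), the intersections are transverse. An intersection and its image under $f_{E_-}^Q$ have the same crossing direction. Between them there is therefore an intersection with the opposite direction.

Each of these two points is a transverse homoclinic point of the saddle orbit. By the Birkhoff–Smale construction, for every large $k$ there is a periodic orbit that follows its homoclinic excursion once and makes $k$ further revolutions near the saddle orbit. Its trace is $b\Lambda^k(1+o(1))$. Here $b\ne0$ is the unstable-to-unstable entry of the derivative along the excursion, and its sign is the crossing direction. For one of the two points, the trace is therefore less than $-2$ for large $k$.

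In one period $Q'$, this orbit moves by exactly one cell relative to the saddle orbit. Its number of turns is thus $P'=Q'P/Q\pm1/Q$, so $|P'Q-PQ'|=1$. Hence $P'$ and $Q'$ are coprime, and $P'/Q'\to P/Q$ as $k\to\infty$. ∎

### 4.4 Continuation in the energy

Choose the orbit of Lemma 6 with $Q'\ge5$, $P'/Q'<\alpha(E_+)$ and $|P'/Q'-P/Q|<\tau_b\rho/100$.

For $E\in W$, consider any periodic orbit in $\{0<J\le\rho\}$ with rotation number $P'/Q'$. Averaging the angular advance shows that the mean $\bar J$ of $J$ on the orbit satisfies

$$\tau_b\bar J/2\le P'/Q'-\alpha(E)\le2\tau_b\bar J.\tag{17}$$

This has two consequences. There is no such orbit at $E_+$. Also $\bar J<\rho/2$, so the orbit lies inside the invariant circle and does not touch $\{J=\rho\}$.

Continue our orbit from $E_-$ towards $E_+$ by the implicit function theorem, for as long as its trace is less than 2. By local uniqueness it does not meet the centre during this continuation. It keeps its rotation number, and by (17) it stays in $\{J<\rho\}$. It cannot reach $E_+$. So the continuation ends at some energy $E_s$, with a limit point that is a fixed point of $f_{E_s}^{Q'}$ of trace 2. There are two cases.

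- If the limit point is not the centre, it has rotation number $P'/Q'$ and hence minimal period $Q'$. By (a), we are in case (S).
- If it is the centre, (17) gives $\alpha(E_s)=P'/Q'$. By (b), we are in case (R) with denominator $Q'$.

In either case our orbit has trace less than 2, so just before $E_s$ it is the bifurcating elliptic orbit. By (15), its twist is negative there.

The trace was less than $-2$ at $E_-$. Let $E_t$ be the last energy before $E_s$ at which it equals $-1$. Between $E_t$ and $E_s$ the trace lies in $(-1,2)$. On this interval the orbit is elliptic, its own rotation number lies in $(0,1/3)$, and its twist is continuous. By (b) and (16), the twist tends to $+\infty$ at $E_t$.

The twist therefore vanishes at some intermediate energy. By (b) the rotation number there is irrational, and by (c) $\alpha'\tau'\upsilon\ne0$. So the orbit is twistless of every order. Since $E_b$ can be arbitrarily close to the initial energy, and $\rho$ and $W$ arbitrarily small, Theorem 2 follows. ∎

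## 5 Discussion and conclusions

In two degrees of freedom, the Berry–Robnik picture cannot hold for all correlation functions of generic systems. Almost every mixed system contains a twistless orbit (section 4), and one such orbit produces clusters of polynomial size within a mean spacing (section 3). The failure occurs on an open dense set and with probability one, and it needs no symmetry. For $n\ge9$ it occurs at every small $\hbar$, so averaging over $\hbar$ does not remove it. The proof also allows any real smooth bounded subprincipal symbol, since this changes only $h_1$.

The clusters we construct contain a vanishing fraction of the levels. Our results therefore neither prove nor disprove the convergence of $\mathrm E_\hbar(k,L)$ to (2) at fixed $k$, or that of the spacing distribution. They show that such convergence cannot extend to the high moments or correlation functions. They also show that the corrections to (2) have a tail at least as heavy as (5).

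We do not claim that the orders 7 and 9 are optimal, and the correlations of orders 2 to 6 are not decided here. The argument uses the dependence of the classical dynamics on the energy, so it does not cover scaling systems such as billiards. It does not treat three or more freedoms. For Schrödinger operators we have obtained an open set of potentials, but not almost every potential.
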